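\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}

\title{A Kadison--Singer theorem for the moments of marginals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the theorem of Marcus, Spielman and Srivastava from second moments to $p$th moments, for every $p>2$. If $\sum_i|\ip{a_i}{x}|^p\le1$ on the unit sphere and $\|a_i\|_2^p\le\delta$, then the vectors $a_i$ split into two classes whose $p$th moments agree to within $C_p\sqrt\delta$ in every direction. The bound is dimension-free and of optimal order, and it also holds for signed sums of rank-one tensors. Under the minimal assumptions of Gu\'edon and Rudelson, we show that $N=O(n^{p/2}/\varepsilon^2)$ suitably coupled copies of a random vector in $\R^n$ almost surely approximate the $p$th moments of all its marginals to within $\varepsilon$. This is optimal in both $n$ and $\varepsilon$ for $\varepsilon\ge n^{-1/2}$.
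\end{abstract}

\section{Introduction}

\subsection{The oversampling problem}

Let $X_1,\ldots,X_N$ be random vectors in $\R^n$ and let $p\ge2$. We ask how large $N$ has to be for the inequality
\begin{equation}\label{approx}
\sup_{x\in S^{n-1}}\Biggl|\frac1N\sum_{i=1}^N\bigl(|\ip{X_i}{x}|^p-\E|\ip{X_i}{x}|^p\bigr)\Biggr|\le\varepsilon
\end{equation}
to hold. The weakest of the standard assumptions is that, for some $K,L\ge1$,
\begin{equation}\label{minimal}
\|X_i\|_2\le K\sqrt n\quad\text{a.s.},\qquad
(\E|\ip{X_i}{x}|^p)^{1/p}\le L\quad\text{for all }x\in S^{n-1}.
\end{equation}
For independent copies of such a vector, $N=O(n^{p/2}\log n)$ is enough. This is due to Rudelson \cite{R} for $p=2$ and to Gu\'edon and Rudelson \cite{GR} for $p>2$. The logarithm disappears if the tails are lighter. Adamczak et al.\ \cite{ALPT} removed it for subexponential marginals, Vershynin \cite{V} for $p>2$ under $4p$ moments, and Tikhomirov \cite{T} for $p=2$ under any moment higher than the second.

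Under (\ref{minimal}) alone, an independent sample does need the logarithm. Let $X$ equal each of the vectors $\sqrt n\,e_j$ with probability $n^{-p/2}$, and let it vanish otherwise. For $\varepsilon<1$, inequality (\ref{approx}) requires all $n$ of these vectors to appear, which takes about $n^{p/2}\log n$ draws.

For $p=2$, the solution of the Kadison--Singer problem by Marcus, Spielman and Srivastava \cite{MSS} shows that a well-chosen sample escapes this obstruction. In Weaver's formulation \cite{W}, it says that if $\sum_i a_ia_i^{\mathsf T}=I$ and $\|a_i\|_2^2\le\delta$, then $\|\sum_i\pm a_ia_i^{\mathsf T}\|=O(\sqrt\delta)$ for some signs, whatever the dimension. Kyng, Luh and Song \cite{KLS} showed that $\sum_i a_ia_i^{\mathsf T}\preceq I$ suffices. These proofs rest on characteristic polynomials of matrices. They reach even integers $p$ through the tensor powers $a_i^{\otimes p/2}$, in the manner of Schechtman \cite{S}. For other exponents, starting with tensors of order three, this reduction is not available.

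\subsection{Distributions with $p$ moments: Main results}

We prove a theorem of this kind for all $p>2$. A \emph{coupling} of $X_1,\ldots,X_N$ is a joint distribution under which every $X_i$ keeps its own law.

\begin{theorem}[Kadison--Singer for $p$th moments]\label{main}
Let $p>2$ and $\delta,\sigma>0$. Let $X_1,\ldots,X_N$ be random vectors in $\R^n$ with
\[
\|X_i\|_2^p\le\delta\quad\text{a.s.},\qquad
\sum_{i=1}^N\E|\ip{X_i}{x}|^p\le\sigma\quad\text{for all }x\in S^{n-1}.
\]
Then there is a coupling under which, almost surely,
\begin{equation}\label{eq main}
\sup_{x\in S^{n-1}}\Biggl|\sum_{i=1}^N\bigl(|\ip{X_i}{x}|^p-\E|\ip{X_i}{x}|^p\bigr)\Biggr|\le C_p\bigl(\sqrt{\sigma\delta}+\delta\bigr).
\end{equation}
If the $X_i$ are independent, then (\ref{eq main}) holds with positive probability. The constant $C_p$ depends only on $p$.
\end{theorem}

Applying this to the vectors $N^{-1/p}X_i$ gives the following. It shows that under (\ref{minimal}) the logarithm is caused by independence alone.

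\begin{corollary}[Approximation of marginals]\label{sampling}
Let $p>2$ and $\varepsilon\in(0,1)$. Suppose that $X_1,\ldots,X_N$ satisfy (\ref{minimal}) and that
\[
N\ge C_p(KL)^p\,n^{p/2}/\varepsilon^2 .
\]
Then (\ref{approx}) holds almost surely under a suitable coupling, and with positive probability under the independent one.
\end{corollary}

The deterministic form of Theorem~\ref{main} is the counterpart of Weaver's statement.

\begin{corollary}[Partitions]\label{partition}
Let $p>2$ and $\delta\in(0,1]$, and let $a_1,\ldots,a_m\in\R^n$ satisfy
\begin{equation}\label{weaver}
\|a_i\|_2^p\le\delta,\qquad \sum_{i=1}^m|\ip{a_i}{x}|^p\le1\quad\text{for all }x\in S^{n-1}.
\end{equation}
For every $r\ge2$ there is a partition $I_1,\ldots,I_r$ of $\{1,\ldots,m\}$ such that, for all $s\le r$ and $x\in S^{n-1}$,
\[
\Biggl|\sum_{i\in I_s}|\ip{a_i}{x}|^p-\frac1r\sum_{i=1}^m|\ip{a_i}{x}|^p\Biggr|\le C_p\bigl(\sqrt{\delta/r}+\delta\bigr).
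\]
\end{corollary}

\begin{corollary}[Rank-one tensors]\label{tensors}
Let $p\ge3$ be an integer and $\delta\in(0,1]$. Suppose that each of the families $(a_i^{1})_{i\le m},\ldots,(a_i^{p})_{i\le m}$ satisfies (\ref{weaver}). Then there are signs $\xi_i$ such that
\[
\sup_{x_1,\ldots,x_p\in S^{n-1}}\Biggl|\sum_{i=1}^m\xi_i\ip{a_i^{1}}{x_1}\cdots\ip{a_i^{p}}{x_p}\Biggr|\le C_p\sqrt\delta .
\]
\end{corollary}

\begin{remarks}
1. The closest earlier result for general $p>2$ is due to Pellegrino and Teixeira \cite{PT}. They removed the logarithm from the embedding theorem of Bourgain, Lindenstrauss and Milman \cite{BLM}: for every $\eta>0$, the norm of any $n$-dimensional subspace of $L_p$ can be discretized with $C_{p,\eta}\,\varepsilon^{-2-\eta}n^{p/2}$ weighted points. Equal weights are the subject of \cite{EW}. The theorem of \cite{PT} controls the relative error, while we control the absolute error on the Euclidean sphere, so our results do not contain it. In the other direction, the argument of \cite{PT} depends on the dimension, and it discards and reweights vectors. Our bounds are dimension-free, partition all the vectors, and have the sharp dependence on the accuracy.

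2. For an operator $U$ on $\ell_2^n$, let $\pi_p^{(N)}(U)$ be its $p$-summing norm computed with $N$ vectors \cite{JS}. In Section~\ref{s: sampling} we deduce that
\begin{equation}\label{summing}
\pi_p(U)\le(1+\varepsilon)\,\pi_p^{(N)}(U)\qquad\text{for }N\ge C_p\,n^{p/2}/\varepsilon^2 .
\end{equation}
The bound for Hilbert domains in \cite{PT} has an additional factor $\log(2/\varepsilon)$.
\end{remarks}

\subsection{On the optimality of the results}

The order $\sqrt\delta$ cannot be improved. Take $\delta=1/m$ and $a_i=m^{-1/p}(e_0+e_i)/\sqrt2$ in $\R^{m+1}$. Given signs $\xi_i$, put $h=m^{-1/2}$ and $x^\pm=(e_0\pm h\sum_i\xi_ie_i)/\sqrt2$. The values of $\sum_i\xi_i|\ip{a_i}{x}|^p$ at $x^+$ and $x^-$ differ by
\[
2^{-p}\bigl((1+h)^p-(1-h)^p\bigr)\ge2^{-p}\sqrt\delta .
\]

A similar example shows that Corollary~\ref{sampling} is sharp. Let $X$ equal $\sqrt{n/2}\,(e_n+e_j)$ with probability $n^{-p/2}/(n-1)$ for each $j<n$, and let it vanish otherwise. Then (\ref{minimal}) holds with $K=L=1$. Suppose that $N=\lambda n^{p/2}$ points of the support satisfy (\ref{approx}), where $\varepsilon\le2^{-p/2-1}$ and $\lambda\le(n-1)/8$. Testing on $e_n$ shows that the number $s$ of nonzero points lies between $\lambda/2$ and $2\lambda$. Let $J$ be the set of indices $j$ that occur, and let $h=|J|^{-1/2}$. The signed errors at the two vectors $(e_n\pm h\sum_{j\in J}e_j)/\sqrt2$ differ by at least
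\[
\Bigl(\frac s\lambda-\frac{|J|}{n-1}\Bigr)2^{-p}h\ge\frac{2^{-p-2}}{\sqrt{2\lambda}} .
\]
Hence every coupling needs $N\ge c_p\,n^{p/2}\min(n,\varepsilon^{-2})$.

Finally, Corollary~\ref{partition} is false for $1\le p<2$. The vectors $a_i=n^{1/2-1/p}e_i$ satisfy (\ref{weaver}) with $\delta=n^{p/2-1}\to0$. Split them into two classes, and let $x$ be the normalized indicator of the larger one. Its $p$th moment at $x$ is at least $1/2$, and that of the other class is zero.

\subsection{Heuristics of the proof of Theorem~\ref{main}}

The main task is to find signs with discrepancy $O(\sqrt M)$ for vectors of length at most one whose $p$th moment is at most $M$. We write $u_+^p$ as a mixture of dilates of one ramp function $\varphi$. For $\|x\|_2\le R$, the vector $(\varphi(\ip{a_i}{x}))_i$ has at most $MR^p$ nonzero entries. If its support were fixed, random signs would have discrepancy $R\sqrt{MR^p}$ on such vectors. The scale $R$ enters the mixture with weight $R^{-p}$, so these bounds are summable precisely when $p>2$.

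The support does move with $x$, and a union bound over its positions produces the logarithm. We cut the support into \emph{cells}, in such a way that few cells pass through any given index. To impose the constraints of all cells at once, we prove a local lemma for Gaussian seminorms. It uses the signing criterion behind the recent proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL}, and it tolerates about $\sqrt M$ constraints per index that fail with constant probability. The cells needed for an accurate approximation are still too numerous for this. So we use a coarse and a fine family. The coarse family is small enough. The difference between the two approximations has so small a variance that the size of the fine family does no harm.

Approximating $x$ by a short combination of the given vectors is also the idea of the decoupling in \cite{V}. Bilu and Linial \cite{BL} combined connected supports with the Lov\'asz local lemma to sign graphs. Greedy approximations are split along a graph of large inner products in \cite{PT} as well.

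\subsection{Organization of the paper}

Section~\ref{s: balancing} contains the Gaussian local lemma, and Section~\ref{s: local} constructs the cells. They are combined in Section~\ref{s: signs} to prove a signing theorem, from which Section~\ref{s: sampling} derives the results stated above.

We write $[m]=\{1,\ldots,m\}$ and $u_+=\max(u,0)$. The coordinate projection onto $B\subseteq[m]$ is denoted $P_B$, and $g$ is a standard Gaussian vector. In Sections~\ref{s: local} and~\ref{s: signs}, the constants $C,C_0,C_1,\ldots$ depend only on the exponent $q$ fixed there. The Sudakov--Fernique inequality and Gaussian concentration can be found in \cite{LT}.

\section{Balancing}\label{s: balancing}

For even $m$, call $\xi\in\{-1,1\}^m$ \emph{paired} if $\xi_{2l}=-\xi_{2l-1}$ for all $l$. The next statement is a local variant of Banaszczyk's theorem \cite{Ba}.

\begin{proposition}[Gaussian local lemma]\label{gll}
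Let $m$ be even and let $(\|\cdot\|_\alpha)$ be a finite family of seminorms on $\R^m$. Put $\rho_\alpha=\PP\{\|g\|_\alpha>1\}$. Assume that $\rho_\alpha\le1/2$ for all $\alpha$ and that
\begin{equation}\label{local condition}
\sum_\alpha\rho_\alpha\|e_i\|_\alpha\le1,\qquad i=1,\ldots,m.
\end{equation}
Then some paired $\xi\in\{-1,1\}^m$ satisfies $\|\xi\|_\alpha\le102$ for all $\alpha$.
\end{proposition}

We need the criterion of \cite{GFL} in the form given by Karingula and Lovett \cite{KL}. They work with finitely supported measures, so we repeat their argument for general ones. Here $\mu+v$ is the translate of $\mu$ by $v$, and $d_{TV}(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$.

\begin{lemma}[\cite{GFL,KL}]\label{shift}
Let $\mu$ be a compactly supported probability measure on $\R^d$ with barycenter $b$. If $d_{TV}(\mu,\mu+6v_l)\le1/3$ for $l=1,\ldots,r$, then $b+\sum_l\xi_lv_l\in\conv(\supp\mu)$ for some signs $\xi_l$.
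\end{lemma}

\begin{proof}
We use induction on $r$, for all $d$ at once. The case $r=0$ is clear. Put $v=v_r$ and $\mu_\pm=\mu\pm3v$, and define a probability measure on $\R^{d+1}$ by
\[
\nu=\tfrac12(\mu_+\vee\mu_-)\otimes\delta_0+\tfrac12(\mu_+\wedge\mu_-)\otimes\delta_1 .
\]
Its barycenter is $(b,\beta)$, where $\beta=\frac12(1-d_{TV}(\mu_+,\mu_-))\ge1/3$. The inequality
\[
|s\vee t-s'\vee t'|+|s\wedge t-s'\wedge t'|\le|s-s'|+|t-t'|,
\]
applied to densities, gives $d_{TV}(\nu,\nu+(6v_l,0))\le1/3$ for $l<r$. By induction, for some $w=b+\sum_{l<r}\xi_lv_l$, the point $(w,\beta)$ is a convex combination of points $(y,0)$ and $(y,1)$ of $\supp\nu$. The latter have total weight $\beta$.

Let $Q=\conv(\supp\mu)$. For each point $(y,0)$, at least one of $y\pm3v$ lies in $Q$, and we move $y$ there. This changes the convex combination by $sv$ with $|s|\le3(1-\beta)\le2$. For each point $(y,1)$, the whole segment $[y-3v,y+3v]$ lies in $Q$. Since $3\beta\ge1$, it follows that $w+(s+t)v\in Q$ whenever $|t|\le1$. We choose $t$ so that $s+t=\pm1$.
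\end{proof}

\begin{proof}[Proof of Proposition~\ref{gll}]
Let $V:\R^{m/2}\to\R^m$ be the isometry with $Ve_l=(e_{2l-1}-e_{2l})/\sqrt2$. Put $|z|_\alpha=\|Vz\|_\alpha$, and let $\gamma$ be the standard Gaussian measure on $\R^{m/2}$. Anderson's inequality \cite{An} gives $\gamma\{|z|_\alpha>1\}\le\rho_\alpha$, and (\ref{local condition}) gives $\sum_\alpha\rho_\alpha|e_l|_\alpha\le\sqrt2$. We add to the family a multiple of the Euclidean norm, so small that its $\rho_\alpha$ is at most $1/2$ and these sums remain at most $3/2$.

The functions $\chi_\alpha(z)=\min(1,(2-|z|_\alpha)_+)$ are even, log-concave and Lipschitz. Define a symmetric, compactly supported probability measure by
\[
d\mu=Z^{-1}\prod_\alpha\chi_\alpha\,d\gamma,
\]
and let $\psi$ be its Lebesgue density. Royen's Gaussian correlation inequality \cite{Ro} implies that
\[
\int_AF\,d\gamma\ge\gamma(A)\int F\,d\gamma
\]
for every closed symmetric convex set $A$ and every even log-concave function $F$. Taking slabs for $A$, we get $\int|z_l|\,d\mu\le\int|z_l|\,d\gamma\le1$. Taking $A=\{|z|_\alpha\le1\}$ and $F=F_\alpha:=\prod_{\alpha'\ne\alpha}\chi_{\alpha'}$, we get
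\[
Z\ge(1-\rho_\alpha)\int F_\alpha\,d\gamma,\qquad
\int_{\{|z|_\alpha>1\}}F_\alpha\,d\gamma\le\rho_\alpha\int F_\alpha\,d\gamma\le2\rho_\alpha Z .
\]
Since $|\partial_l\chi_\alpha|\le|e_l|_\alpha\mathbf 1_{\{|z|_\alpha>1\}}$ almost everywhere, the product rule yields
\[
\int|\partial_l\psi|\,dz\le\int|z_l|\,d\mu+2\sum_\alpha\rho_\alpha|e_l|_\alpha\le4 .
\]
Hence $d_{TV}(\mu,\mu+e_l/6)\le1/3$. Lemma~\ref{shift} with $v_l=e_l/36$ gives a sign vector $\xi'$ with $|\xi'/36|_\alpha\le2$ for all $\alpha$. The vector $\xi=\sqrt2\,V\xi'$ is paired, and $\|\xi\|_\alpha\le72\sqrt2\le102$.
\end{proof}

\section{Localization}\label{s: local}

In this section $q\ge2$, $M\ge3$, and the vectors $a_1,\ldots,a_m\in\R^n$ satisfy
\begin{equation}\label{weak}
\|a_i\|_2\le1,\qquad \bigl|\{i:|\ip{a_i}{x}|\ge1\}\bigr|\le M\|x\|_2^q\quad\text{for all }x\in\R^n .
\end{equation}
We study the vectors
\[
f(x)=\bigl(\varphi(\ip{a_i}{x})\bigr)_{i\le m}\in[0,1]^m,\qquad\text{where }\varphi(u)=\min(1,(u-7)_+).
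\]

\begin{proposition}[Localization]\label{cells}
Let $R\ge2$ and $T\ge16R^2$ be integers. There is a family of pairs $(B,k)$, called cells of order $k$, with $\emptyset\ne B\subseteq[m]$ and $k\in\{1,\ldots,12R^2\}$, which has the following properties.
\begin{enumerate}
\item[(a)] Every cell satisfies $|B|\le Mk^{q/2}$.
\item[(b)] Every index $i$ belongs to at most $(T\log M)^{Ck}$ cells of order $k$.
\item[(c)] If $\|x\|_2\le R$, then there are cells $(B_c,k_c)$ and vectors $x_c$ such that $\|x_c\|_2^2\le k_c$, $\sum_ck_c\le12R^2$ and
\[
\Bigl\|f(x)-\sum_cP_{B_c}f(x_c)\Bigr\|_1\le CR^{q+3}M/\sqrt T .
\]
\end{enumerate}
\end{proposition}

It matters that (b) involves $\log M$ rather than $M$. We achieve this by building the cells from a sparse set of indices. The first lemma is the classical perceptron argument \cite{No}.

\begin{lemma}[Greedy approximation]\label{greedy}
Let $J\subseteq[m]$, $x\in\R^n$ and $\eta>0$. There is a sum $y$ of at most $\|x\|_2^2/\eta^2$ terms $\pm\eta a_j$ with $j\in J$, repetitions allowed, such that $\|x-y\|_2\le\|x\|_2$ and $|\ip{a_j}{x-y}|\le\eta$ for all $j\in J$.
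\end{lemma}

\begin{proof}
Start from $y=0$. As long as $|\ip{a_j}{x-y}|>\eta$ for some $j\in J$, add $\pm\eta a_j$ to $y$, with the sign of this inner product. Each step lowers $\|x-y\|_2^2$ by at least $\eta^2$.
\end{proof}

Define the neighborhoods
\[
\Gamma(j)=\{j\}\cup\{i:|\ip{a_i}{a_j}|\ge1/T\}.
\]
The relation $i\in\Gamma(j)$ is symmetric. By (\ref{weak}) with $x=Ta_j$, we have $|\Gamma(j)|\le D:=2MT^q$. The next lemma gives a local version of an $\varepsilon$-net in the sense of \cite{HW}.

\begin{lemma}[Test set]\label{net}
Let $\Delta=120\,T^{q+3}\log D$. There is a set $S\subseteq[m]$ such that, for every $j\in[m]$:
\begin{enumerate}
\item[(i)] $|S\cap\Gamma(j)|\le\Delta$;
\item[(ii)] if $\|h\|_2\le T$ and $|\ip{a_l}{h}|\le1$ for all $l\in S\cap\Gamma(j)$, then $|\ip{a_i}{h}|\le3$ for all but at most $M/T$ indices $i\in\Gamma(j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta=10T^3(\log D)/M$, so that $\Delta=6\theta D$. If $\theta\ge1$, take $S=[m]$. Otherwise, put each index into $S$ independently with probability $\theta$.

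For a sum $y$ of at most $T^2$ terms $\pm a_l$ with $l\in\Gamma(j)$, let $U_y=\{i\in\Gamma(j):|\ip{a_i}{y}|>2\}$. There are at most $(2D+1)^{T^2}\le D^{2T^2}$ such sums. Let $\mathcal E_j$ be the event that (i) fails for $j$, or that $S$ misses some $U_y$ with $|U_y|>M/T$. By Chernoff's inequality and the union bound,
\[
\PP(\mathcal E_j)\le2^{-\Delta}+D^{2T^2}e^{-\theta M/T}=2^{-\Delta}+D^{-8T^2}\le D^{-3}.
\]
The event $\mathcal E_j$ is determined by $S\cap\Gamma(j)$, and $\Gamma(j)$ meets $\Gamma(j')$ for at most $D^2$ indices $j'$. By the Lov\'asz local lemma \cite{AS}, some $S$ avoids all these events.

Given $h$ as in (ii), apply Lemma~\ref{greedy} to $h$ with $J=\Gamma(j)$ and $\eta=1$. The resulting set $U_y$ misses $S$, so $|U_y|\le M/T$. It also contains every $i\in\Gamma(j)$ with $|\ip{a_i}{h}|>3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cells}]
\emph{Step 1: The cells.} Call $j,j'\in S$ \emph{linked} if there are $l,l'\in S$ with $l\in\Gamma(j)$, $l'\in\Gamma(l)$ and $j'\in\Gamma(l')$. Each element of $S$ is linked to at most $\Delta^3$ elements, including itself.

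Let $k\le12R^2$. Consider a sum $y$ of at most $k$ terms $\pm a_j$ with $j\in S$, such that $\|y\|_2^2\le k$ and the indices used form a connected set under linking. If $B=\{i:|\ip{a_i}{y}|\ge1\}$ is nonempty, we declare $(B,k)$ a cell. Property (a) follows from (\ref{weak}).

Since $k<T$, if $i\in B$ then one of the indices used lies in $S\cap\Gamma(i)$. List the terms starting with that one, so that every later index is linked to an earlier one. There are at most $k(2k\Delta^3)^k\le(T\log M)^{Ck}$ such lists, which proves (b).

\emph{Step 2: Splitting $x$.} Let $\|x\|_2\le R$. Lemma~\ref{greedy} with $J=S$ and $\eta=1$ gives a sum $y$ of at most $R^2$ terms. Split its set of indices into connected components $\tau_c$ under linking, and write $y=\sum_cy_c$ accordingly. Put
\[
B_c=\{i:|\ip{a_i}{y_c}|\ge1\},\qquad W_c=\bigcup_{j\in\tau_c}\Gamma(j),\qquad S_c=S\cap W_c .
\]
Then $B_c\subseteq W_c$ and $\tau_c\subseteq S_c$. Different components are not linked, so the sets $S_c$ are disjoint and
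\begin{equation}\label{separated}
|\ip{a_l}{a_{l'}}|<1/T\qquad\text{for }l\in S_c,\ l'\in S_d,\ c\ne d .
\end{equation}

Apply Lemma~\ref{greedy} to $x$ once more, now with $J=\bigcup_cS_c$ and $\eta=R/\sqrt T$. This gives a sum $x'$ of at most $T$ terms. Let $x_c$ collect those whose indices lie in $S_c$. Both $y$ and $x'$ have norm at most $2R$. Expanding their squares and using (\ref{separated}), we obtain
\begin{equation}\label{energy}
\sum_c\|y_c\|_2^2\le4R^2+\frac{R^4}T\le5R^2,\qquad
\sum_c\|x_c\|_2^2\le4R^2+\frac{(\eta T)^2}T=5R^2 .
\end{equation}
Let $k_c$ be the number of terms in $y_c$ plus $\lceil\|y_c\|_2^2+\|x_c\|_2^2\rceil$. Then $\sum_ck_c\le12R^2$, and $(B_c,k_c)$ is a cell unless $B_c$ is empty. Components with empty $B_c$ contribute nothing to the sum in (c).

\emph{Step 3: From $S$ to the other indices.} For $l\in S_c$ and $d\ne c$, Lemma~\ref{greedy} and (\ref{separated}) give
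\[
|\ip{a_l}{x-x_c}|\le2\eta,\qquad|\ip{a_l}{x-y_c}|\le2,\qquad|\ip{a_l}{y_d}|\le1/4 .
\]
By (\ref{energy}), the vectors $(x-x_c)/(2\eta)$, $(x-y_c)/2$ and $4y_d$ have norm at most $T$. Apply Lemma~\ref{net}(ii) to each of them, for every $c$ and every $j\in\tau_c$. Apart from at most $R^2(R^2+1)M/T$ exceptional indices in total, every $i\in W_c$ satisfies
\begin{equation}\label{transfer}
|\ip{a_i}{x-x_c}|\le6\eta,\qquad|\ip{a_i}{x-y_c}|\le6,\qquad|\ip{a_i}{y_d}|\le3/4\quad(d\ne c).
\end{equation}

We also regard the indices in $E=\{i:|\ip{a_i}{x-y}|>3\}$ as exceptional. To count them, take a maximal set $E'\subseteq E$ in which no two distinct indices are neighbors. Any $t$ elements of $E'$, where $1\le t\le T$, satisfy for suitable signs
\[
3t<R\Bigl\|\sum\pm a_j\Bigr\|_2\le R\sqrt{t+t^2/T}\le R\sqrt{2t}.
\]
Thus $t<R^2<T$, and so $|E'|<R^2$. The sets $\Gamma(j)$, $j\in E'$, cover $E$. Lemma~\ref{net}(ii) with $h=x-y$ therefore gives $|E|\le R^2M/T$. Altogether there are at most $2R^4M/T$ exceptional indices.

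\emph{Step 4: The error.} An exceptional index contributes at most $R^2$ to the norm in (c). Let $i$ be any other index.

If $i$ lies in no $W_c$, then it lies in no $B_c$, and $|\ip{a_i}{x}|\le3+R^2/T\le7$. Its contribution is zero. If $i\in W_c$, then (\ref{transfer}) shows that $i\notin B_d$ for $d\ne c$. When also $i\notin B_c$, we have $|\ip{a_i}{x}|\le7$, and the contribution is zero again. When $i\in B_c$, it is at most $6\eta$, because $\varphi$ is $1$-Lipschitz.

Finally, $\sum_c|B_c|\le M(5R^2)^{q/2}$ by (\ref{weak}) and (\ref{energy}). The total error is at most
\[
2R^6M/T+6\eta M(5R^2)^{q/2}\le CR^{q+3}M/\sqrt T .\qedhere
\]
\end{proof}

\section{Signed sums of powers}\label{s: signs}

\begin{theorem}[Signs]\label{signs}
Let $q\ge2$ and $M\ge1$, let $m$ be even, and let $a_1,\ldots,a_m$ satisfy (\ref{weak}). There is a paired $\xi\in\{-1,1\}^m$ such that, for all $p>1+q/2$ simultaneously,
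\[
\sup_{x\in S^{n-1}}\Biggl|\sum_{i=1}^m\xi_i\ip{a_i}{x}_+^p\Biggr|\le C_{p,q}\sqrt M .
\]
\end{theorem}

We shall use this with $q=p$, which is allowed exactly when $p>2$.

\begin{proof}
We may assume that $M\ge3$. It suffices to find a paired $\xi$ such that
\begin{equation}\label{ramp}
|\ip{\xi}{f(x)}|\le C\sqrt M\,R^{1+q/2}\sqrt{\log R}\qquad\text{whenever }R\ge2,\ \|x\|_2\le R .
\end{equation}
Indeed, $u_+^p=c_p\int_0^\infty\varphi(Ru)R^{-p-1}\,dR$ by scaling, and $f(Rx)=0$ if $x\in S^{n-1}$ and $R\le7$. So (\ref{ramp}) bounds the supremum in the theorem by
\[
Cc_p\sqrt M\int_7^\infty R^{q/2-p}\sqrt{\log R}\,dR,
\]
and the integral converges.

In (\ref{ramp}) we may take $R$ to be a power of two. We may also assume $R\le m$, since the left-hand side never exceeds $m$. For each such $R$ we construct seminorms whose total contribution to each sum in (\ref{local condition}) is at most $1/R$.

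\emph{Step 1: Two families of cells.} Apply Proposition~\ref{cells} with
\[
T'=\lceil R^{2q+10}\log^2M\rceil\qquad\text{and with}\qquad T''=\lceil R^{2q+10}M^2\rceil .
\]
Call the resulting cells \emph{coarse} and \emph{fine}. An index belongs to at most $(R\log M)^{C_1k}$ coarse cells and at most $(RM)^{C_1k}$ fine cells of order $k$.

For $\|x\|_2\le R$, let $u'$ and $u''$ be the coarse and fine approximations of $f(x)$ given by (c). Their entries lie in $[0,12R^2]$. Using $\|w\|_2^2\le\|w\|_1\|w\|_\infty$, we obtain
\begin{equation}\label{two levels}
\|f(x)-u''\|_1\le C,\qquad\|u''-u'\|_2^2\le C_0M/\log M .
\end{equation}

For a cell $\alpha=(B,k)$, put $F_\alpha=\{\pm P_Bf(x):\|x\|_2^2\le k\}$. Let $\kappa=(q+2)/4\ge1$. Since $\varphi$ is $1$-Lipschitz and $f(0)=0$, the Sudakov--Fernique inequality gives
\begin{equation}\label{width}
\E\sup_{u\in F_\alpha}\ip{g}{u}\le2\sqrt k\;\E\Bigl\|\sum_{i\in B}g_ia_i\Bigr\|_2\le2\sqrt{k|B|}\le2\sqrt M\,k^\kappa .
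\end{equation}
Set
\[
t_k=A\sqrt M\,k^\kappa\sqrt{\log R},
\]
where $A\ge5$ will be chosen large depending only on $q$. The right-hand side of (\ref{width}) is at most $t_k/2$.

\emph{Step 2: The coarse constraints.} For each coarse cell $\alpha=(B,k)$, define
\begin{equation}\label{seminorm}
\|z\|_\alpha=t_k^{-1}\sup_{u\in F_\alpha}\ip{z}{u}.
\end{equation}
Then $\|e_i\|_\alpha\le M^{-1/2}$ for $i\in B$, and $\|e_i\|_\alpha=0$ otherwise. Every $u\in F_\alpha$ satisfies $\|u\|_2^2\le Mk^{q/2}$, so Gaussian concentration yields
\[
\rho_\alpha\le\exp\Bigl(-\frac{t_k^2}{8Mk^{q/2}}\Bigr)=R^{-A^2k/8}.
\]
For $k\le12R^2$ we have
\[
(\log M)^{C_1k}\le C\sqrt M\,R^{4C_1k}.
\]
This is clear if $\log M\le R^4$. Otherwise $k\le12\sqrt{\log M}$, and the left-hand side is at most $\exp(12C_1\sqrt{\log M}\log\log M)\le C\sqrt M$. Consequently, for large $A$ and every $i$,
\[
\sum_{\alpha\text{ coarse}}\rho_\alpha\|e_i\|_\alpha\le C\sum_{k\ge1}R^{(5C_1-A^2/8)k}\le\frac1{2R}.
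\]

\emph{Step 3: The constraints for the difference.} A \emph{cluster} is a multiset of cells, coarse or fine, whose intersection graph is connected and whose orders add up to some $k\le24R^2$. We call $k$ its order, and the union of its cells its support. The support has at most $Mk^{q/2}$ elements.

At most $(RM)^{C_2k}$ clusters of order $k$ have a given index $i$ in their support. To see this, list the cells so that the first contains $i$ and each later one meets the union of its predecessors. There are at most $2^k$ possible sequences of orders. A cell of order $k'$ in the list is specified by a point of that union (or by $i$, for the first cell) and by one of at most $2(RM)^{C_1k'}$ cells through that point. This leaves at most $2^k(2Mk^{q/2})^k(RM)^{C_1k}\le(RM)^{C_2k}$ possibilities.

For a cluster $\alpha$ of order $k$ with cells $\alpha_1,\ldots,\alpha_s$, put
\[
F_\alpha=\bigl\{u\in F_{\alpha_1}+\cdots+F_{\alpha_s}:\ \|u\|_2^2\le C_0M/\log M\bigr\},
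\]
and define $\|\cdot\|_\alpha$ by (\ref{seminorm}). Then $\|e_i\|_\alpha\le k/t_k\le1$ on the support, and $\|e_i\|_\alpha=0$ off it. Summing (\ref{width}) over the cells and using $\kappa\ge1$, we see that $\E\|g\|_\alpha\le1/2$. Since $3\log R\,\log M\ge\log(RM)$, Gaussian concentration now gives
\[
\rho_\alpha\le\exp\Bigl(-\frac{t_k^2\log M}{8C_0M}\Bigr)\le(RM)^{-A^2k/(24C_0)}.
\]
Thus, for large $A$ and every $i$,
\[
\sum_{\alpha\text{ cluster}}\rho_\alpha\|e_i\|_\alpha\le\sum_{k\ge1}(RM)^{(C_2-A^2/(24C_0))k}\le\frac1{2R}.
\]

\emph{Step 4: Choice of the signs.} Collect the seminorms of Steps 2 and 3 for all $R=2,4,8,\ldots$ up to $m$. They form a finite family satisfying (\ref{local condition}), and every $\rho_\alpha$ is at most $1/2$ when $A$ is large. Let $\xi$ be given by Proposition~\ref{gll}.

Fix $R$ and $x$ with $\|x\|_2\le R$, and write
\[
f(x)=(f(x)-u'')+u'+(u''-u').
\]
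By (\ref{two levels}), the first term contributes at most $C$ to $|\ip{\xi}{f(x)}|$. The coarse constraints bound the contribution of the second by $102\sum_ct_{k_c}\le102\,t_{12R^2}$.

For the third term, group the cells that occur in $u'$ and $u''$ into the connected components of their intersection graph. These are clusters with disjoint supports, and their orders add up to at most $24R^2$. The restriction of $u''-u'$ to the support of such a cluster $\alpha$ is the signed sum of the terms belonging to its cells. Its Euclidean norm is at most that of $u''-u'$, so it lies in $F_\alpha$ by (\ref{two levels}). Hence the third term contributes at most $102\,t_{24R^2}$. As $2\kappa=1+q/2$, we have proved (\ref{ramp}).
\end{proof}

\section{Approximation of marginals and partitions}\label{s: sampling}

We pass from signs to samples by repeated halving. For a finite signed measure $\nu$ on the unit ball, write
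\[
[\nu]=\sup_{x\in S^{n-1}}\Bigl|\int\ip{a}{x}_+^p\,d\nu(a)\Bigr| .
\]
Since $|u|^p=u_+^p+(-u)_+^p$, the same supremum with $|\ip{a}{x}|^p$ as the integrand is at most $2[\nu]$.

\begin{proof}[Proof of Theorem~\ref{main}]
By scaling, we may assume that $\delta=1$. Let $\mu$ be the sum of the laws of the $X_i$, so that $[\mu]\le\sigma$.

\emph{Step 1: A large stratified sample.} Partition the unit ball into finitely many Borel sets of diameter at most $1/(2pN)$, and let $H$ be their number. Realize each $X_i$ as a Borel function on $[0,1)$ such that the preimage of each of these sets is an interval. Choose $J$ with $2^J\ge2HN$. For every $i$, evaluate $X_i$ at a uniform random point of each of the $2^J$ dyadic intervals of length $2^{-J}$. This gives $N$ groups of $2^J$ points.

Let $\nu_J$ give mass $2^{-J}$ to each of these points. On all but $H$ of the dyadic intervals, $\ip{X_i}{x}_+^p$ varies by at most $1/(2N)$. Therefore $[\nu_J-\mu]\le1$ for every outcome.

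\emph{Step 2: Halving.} Suppose that $j\ge1$ and that $2^j$ points remain in each group. Let $\nu_j$ give each of them mass $2^{-j}$. By Chebyshev's inequality, these points satisfy (\ref{weak}) with $q=p$ and $M=2^{j+1}[\nu_j]+1$. Pair them within the groups and apply Theorem~\ref{signs}. To ensure measurability, take the lexicographically first signing that satisfies its bound for our $p$. Keep one of the two sign classes, chosen by a fair coin. Then $2^{j-1}$ points remain in each group, and
\begin{equation}\label{halving}
[\nu_{j-1}-\nu_j]\le C_p\bigl(2^{-j/2}[\nu_j]^{1/2}+2^{-j}\bigr).
\end{equation}
It follows that $[\nu_{j-1}]^{1/2}\le[\nu_j]^{1/2}+C_p'2^{-j/2}$, and hence $[\nu_j]^{1/2}\le\sqrt\sigma+C_p''$ for all $j$. Summing (\ref{halving}) and enlarging $C_p$, we obtain
\[
[\nu_0-\mu]\le C_p(\sqrt\sigma+1).
\]

\emph{Step 3: The coupling.} One point of each group survives. Given the initial sample, every point survives with probability exactly $2^{-J}$. So the survivor of the $i$th group has the law of $X_i$, and the survivors form the required coupling.

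In particular, the bound holds at some point of the product of the supports of the $X_i$. The left-hand side of (\ref{eq main}) is continuous in the sample. After doubling $C_p$, the bound holds on a product neighborhood of that point, which has positive probability for independent vectors.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{partition}]
We follow the reduction in \cite{MSS}. Let $X_i\in(\R^n)^r$ carry $a_i$ in a uniformly chosen block and zero in the others. For a unit vector $x=(x_1,\ldots,x_r)$,
\[
\sum_i\E|\ip{X_i}{x}|^p\le\frac1r\sum_s\|x_s\|_2^p\le\frac1r .
\]
Apply Theorem~\ref{main} with $\sigma=1/r$ and fix an outcome satisfying (\ref{eq main}). Let $I_s$ be the set of indices placed in the $s$th block, and test (\ref{eq main}) on the vectors supported in that block.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tensors}]
Put $a_i=p^{-1/2}\delta^{-1/p}(a_i^{1},\ldots,a_i^{p})\in(\R^n)^p$, and append a zero vector if $m$ is odd. Then $\|a_i\|_2\le1$, and Minkowski's inequality gives $\sum_i|\ip{a_i}{x}|^p\le1/\delta$ on the unit sphere. Apply Theorem~\ref{signs} with $q=p$ and $M=1/\delta$. Since $u^p=u_+^p+(-1)^p(-u)_+^p$, the polynomial $\sum_i\xi_i\ip{a_i}{x}^p$ is bounded by $C_p\delta^{-1/2}$ on the unit sphere. By polarization, its symmetric $p$-linear form has norm at most $C_p'\delta^{-1/2}$. Evaluate this form at $x_1,\ldots,x_p$, with $x_s$ placed in the $s$th block, and multiply by $p^{p/2}\delta$.
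\end{proof}

\begin{proof}[Proof of (\ref{summing})]
Recall that $\pi_p(U)^p$ is the supremum of $\sum_j\|Uv_j\|^p$ over finite families with $\sum_j|\ip{v_j}{x}|^p\le1$ on $S^{n-1}$. For $\pi_p^{(N)}(U)$, only families of $N$ vectors are allowed.

Fix an admissible family of nonzero vectors. Averaging over the sphere shows that $Z:=\sum_j\|v_j\|_2^p\le n^{p/2}$. Let $X$ equal $Z^{1/p}v_j/\|v_j\|_2$ with probability $\|v_j\|_2^p/Z$, so that (\ref{minimal}) holds with $K=L=1$. Couple $N$ copies of $X$ as in Corollary~\ref{sampling}. Almost surely, $N^{-1}\sum_i|\ip{X_i}{x}|^p\le1+\varepsilon$ on $S^{n-1}$. Moreover, $N^{-1}\sum_i\|UX_i\|^p$ has mean $\sum_j\|Uv_j\|^p$. An outcome that reaches this mean shows that $\sum_j\|Uv_j\|^p\le(1+\varepsilon)\,\pi_p^{(N)}(U)^p$.
\end{proof}

\end{document}
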